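\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ksp}{K^{\mathrm{sp}}(\Z)}
\newcommand{\Ktop}{K^0_{\mathrm{top}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Irrationality of motivic zeta functions]
{Irrationality of Motivic Zeta Functions via the Hodge Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}


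\begin{abstract}
Larsen and Lunts found a K3 surface over $\Q$ whose motivic zeta function
remains irrational when the Lefschetz class is inverted. We give a short proof
of their theorem, based on the denominators which occur in the Hodge
decomposition of an integral cohomology class. The proof applies to every
non-singular projective surface of positive geometric genus, over any subfield
of $\C$.
\end{abstract}

\maketitle

\section{Introduction}

For a field $k$, the Grothendieck ring $K_0(\Var_k)$ is spanned by the
isomorphism classes $[X]$ of $k$-varieties, subject to
$[X]=[Y]+[X\setminus Y]$ for $Y$ closed in $X$; multiplication comes from the
product of varieties. Write $\L:=[\A^1]$ and $\cM_k:=K_0(\Var_k)[1/\L]$.
Kapranov \cite{Ka} attached to a quasi-projective variety $X$ the
\emph{motivic zeta function}
$$\zeta_X(t):=\sum_{n=0}^\infty[\Sym^nX]\,t^n,\qquad \Sym^nX:=X^n/\Sigma_n.$$
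We call a power series over a commutative ring \emph{rational} if its product
with some polynomial $B(t)$ satisfying $B(0)=1$ is a polynomial.

Kapranov showed that $\zeta_X(t)$ is rational for a curve with a rational
point. Larsen and Lunts \cite{LL1,LL2} showed that it is irrational over
$K_0(\Var_\C)$ for surfaces of non-negative Kodaira dimension, and Shein
\cite{Sh} has extended their result to higher dimensions. These arguments work
modulo $\L$, so they have no bearing on the conjecture of Denef and Loeser
\cite[Conjecture~7.5.1]{DL} that $\zeta_X(t)$ is rational over $\cM_k$. That
conjecture was disproved by Larsen and Lunts in \cite{LL3}, for a particular
K3 surface over $\Q$. Their proof uses Galois actions on mod $l$ \'etale
cohomology, Serre's open image theorem, the modular representation theory of
$\SL_2(\F_l)^2$, Chow motives of quotient varieties, and an extension to
arbitrary fields of G\"ottsche's formula for Hilbert schemes.

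This paper gives a proof which needs none of those five ingredients. It shows
that $\zeta_X(t)$ is irrational over $\cM_k$ whenever $k\subseteq\C$ and $X$ is
a non-singular projective surface with a non-zero regular $2$-form. In
particular, $X$ can be any K3 surface over $\Q$, or over $\C$.

The idea is as follows. The coefficients of a rational power series lie in a
finitely generated ring. For finitely many non-singular projective varieties,
the Hodge projectors, written in integral bases of cohomology, have entries in
a finitely generated ring $R\subset\C$, and the same $R$ serves for all their
products. If $\zeta_X(t)$ is rational, we deduce that a single such $R$ serves
for the projector onto $H^{2n,0}(Y)$, for every $n$ and every non-singular
projective model $Y$ of $\Sym^nX$. However, we construct a class
$x\in H^{2n}(Y,\Z)$ with
$$\int_Yx^{2n,0}\cup x=\frac{v^n}{n!},$$
where $v\neq0$ is independent of $n$. Thus the finitely generated ring $R[1/v]$
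would contain $\Q$, which is impossible.

From \cite{LL3} we keep the plan of applying Bittner's theorem \cite{Bi} with
values in a Grothendieck group whose relations come only from direct sums.
Ekedahl \cite{Ek} did this for finitely generated abelian groups, and Efimov
\cite{Ef} for integral Hodge structures. Our invariants factor through Efimov's
realization, and they are close in spirit to the gluing groups used by Meinsma
\cite{Me} to study L-equivalence. Holomorphic forms of top degree on symmetric
powers are already central in \cite{LL1}, and the $2$-form induced on $Y$ is
Mumford's \cite{Mu}. The class $x$ is modeled on the Chern classes of
tautological bundles on Hilbert schemes \cite{Le}; for the use of topological
$K$-theory as a source of integral classes on those spaces, see Markman
\cite{Ma}. Of the results in this paragraph, the proof assumes only Bittner's.
Beyond it, we use resolution of singularities \cite{Hi}, basic Hodge theory
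\cite{Vo}, and the Riemann--Roch theorem of Atiyah and Hirzebruch \cite{AH}.

In \S2, we introduce the groups which record denominators, and in \S3, we turn
them into additive invariants on $\cM_\C$. The class $x$ is constructed in \S4.
We state and prove the main theorem in \S5.

\section{Graded lattices}

By a \emph{graded lattice} we mean a free abelian group $\Lambda$ of finite
rank together with a decomposition of complex vector spaces
$\Lambda\otimes\C=\bigoplus_{m\in\Z}\Lambda_m$. We write $\pi_m$ for the
projector onto $\Lambda_m$. Direct sums and tensor products are graded in the
usual way.

Let $R$ be a subring of $\C$. (Subrings contain $1$, and a ring is
\emph{finitely generated} if it is so as a $\Z$-algebra.) Define
$$D_m^R(\Lambda):=\operatorname{image}\Bigl(\Lambda\xrightarrow{\ \pi_m\ }
\Lambda\otimes\C\longrightarrow(\Lambda\otimes\C)/(\Lambda\otimes R)\Bigr).$$
This is a quotient of $\Lambda$, hence a finitely generated abelian group, and
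\begin{equation}\label{additive}
D_m^R(\Lambda\oplus\Lambda')\cong D_m^R(\Lambda)\oplus D_m^R(\Lambda').
\end{equation}
It vanishes if and only if the matrix of $\pi_m$ in a $\Z$-basis of $\Lambda$
has entries in $R$. We say that $\Lambda$ \emph{splits over $R$} if
$D_m^R(\Lambda)=0$ for all $m$.

\begin{lem}\label{tensor}
Given finitely many graded lattices, there is a finitely generated ring
$R\subset\C$ over which all their tensor products, with repetitions allowed,
split.
\end{lem}

\begin{proof}
Choose a $\Z$-basis of each lattice, and let $R$ be generated by the matrix
entries of the finitely many non-zero projectors. The given lattices split over
$R$. If $\Lambda$ and $\Lambda'$ split over $R$, so does
$\Lambda\otimes\Lambda'$, since its $m$th projector is
$\sum_{i+j=m}\pi_i\otimes\pi_j$.
\end{proof}

Let $\Ksp$ be the group generated by the isomorphism classes of finitely
generated abelian groups, with relations $[D\oplus D']=[D]+[D']$. By the
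structure theorem, it is free on the classes of $\Z$ and of the non-trivial
cyclic groups of prime power order. In particular,
\begin{equation}\label{faithful}
[D]=0\text{ in }\Ksp\quad\Longrightarrow\quad D=0.
\end{equation}

\section{A family of additive invariants}

In this section and the next, varieties are over $\C$, non-singular varieties
are taken to be connected, and cohomology is singular cohomology. To a
non-singular projective variety $Y$ we attach the graded lattice
$$H(Y):=H^\bullet(Y,\Z)/\text{torsion},\qquad
H(Y)_m:=\bigoplus_{p-q=m}H^{p,q}(Y).$$
Tate twists do not change $p-q$. The K\"unneth, projective bundle and blow-up
formulas for integral Hodge structures
\cite[\S11.3.3, Lemma~7.32, Theorem~7.31]{Vo} therefore give isomorphisms of
graded lattices
\begin{gather}
H(Y_1\times Y_2)\cong H(Y_1)\otimes H(Y_2),\label{kunneth}\\
H(E)\cong H(C)^{\oplus r},\qquad
H(Y')\cong H(Y)\oplus H(C)^{\oplus(r-1)}.\label{blowup}
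\end{gather}
Here $Y'$ is the blow-up of $Y$ along a non-singular closed subvariety $C$ of
codimension $r\ge1$, and $E$ is the exceptional divisor. Bittner's theorem
\cite[Theorem~3.1, Remark~3.2]{Bi} states that the additive group of
$K_0(\Var_\C)$ is presented by the classes of non-singular projective varieties
and the relations $[Y']-[E]=[Y]-[C]$ arising from such blow-ups.

\begin{prop}\label{delta}
For each subring $R\subset\C$ and each $m\ge1$, there is a homomorphism of
additive groups $\delta_m^R\colon\cM_\C\to\Ksp$ such that
$$\delta_m^R([Y]\,\L^j)=[D_m^R(H(Y))]$$
for all non-singular projective $Y$ and all $j\in\Z$. It vanishes on the class
of every variety of dimension less than $m$.
\end{prop}

\begin{proof}
By (\ref{additive}) and (\ref{blowup}), the assignment
$Y\mapsto[D_m^R(H(Y))]$ respects Bittner's relations, so it defines an additive
map $\delta$ on $K_0(\Var_\C)$. Since $[Y]\,\L=[Y\times\bbP^1]-[Y]$ and
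$H(Y\times\bbP^1)\cong H(Y)^{\oplus2}$, we have $\delta(a\L)=\delta(a)$ for
all $a$. Hence $\delta_m^R(a\L^j):=\delta(a)$ is well defined and additive on
$\cM_\C$.

By resolution of singularities and induction on dimension, the class of a
variety of dimension less than $m$ is an integer combination of classes of
non-singular projective varieties $Y$ of dimension less than $m$. For such $Y$
we have $H^{p,q}(Y)=0$ when $p\ge m$, so $\pi_m=0$.
\end{proof}

For a cohomology class $x$, we write $x^{p,q}$ for its component of type
$(p,q)$.

\begin{cor}\label{bounded}
For each finitely generated subring $S\subset\cM_\C$, there is a finitely
generated ring $R\subset\C$ with the following property. If a non-singular
projective variety $Y$ of any dimension $m\ge1$ is birational to an irreducible
variety $V$ with $[V]\in S$, then
$$\int_Yx^{m,0}\cup x\in R\qquad\text{for all }x\in H^m(Y,\Z).$$
\end{cor}

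\begin{proof}
Choose non-singular projective varieties $Y_1,\ldots,Y_s$ such that $S$ lies in
the subring generated by $\L^{-1}$ and the $[Y_i]$. Let $R$ be given by
Lemma~\ref{tensor} for the lattices $H(Y_i)$. Every element of $S$ is an
integer combination of classes $[P]\,\L^j$, where $P$ is a (possibly empty)
product of copies of the $Y_i$. By (\ref{kunneth}), each $H(P)$ splits over
$R$. Thus $\delta_m^R$ vanishes on $S$ for every $m\ge 1$.

As $Y$ and $V$ have isomorphic dense open subsets, $[Y]-[V]$ is a difference of
classes of varieties of dimension less than $m$. Proposition~\ref{delta} gives
$$[D_m^R(H(Y))]=\delta_m^R([Y])=\delta_m^R([V])=0,$$
and so $D_m^R(H(Y))=0$ by (\ref{faithful}). Therefore $x^{m,0}=\pi_m(x)$ is an
$R$-linear combination of integral classes, and its pairing with the integral
class $x$ lies in $R$.
\end{proof}

\section{Symmetric powers of surfaces}

Let $\Ktop(Y)$ be the Grothendieck group of topological complex vector bundles
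on a compact manifold $Y$. An element $\xi\in\Ktop(Y)$ has integral Chern
classes $c_i(\xi)\in H^{2i}(Y,\Z)$. In rational cohomology, Newton's identities
express them in terms of the Chern character:
\begin{equation}\label{newton}
\sum_{i\ge0}c_i(\xi)=\exp\Bigl(\sum_{i\ge1}(-1)^{i-1}(i-1)!\,\ch_i(\xi)\Bigr).
\end{equation}
We use the following case of the differentiable Riemann--Roch theorem
\cite[Theorem~1]{AH}. Here $\td=e^{c_1/2}\hat A$ is the Todd class of the
tangent bundle, and $g_*$ is the Gysin map on rational cohomology.

\begin{thm}[Atiyah--Hirzebruch]\label{RR}
Let $g\colon W\to Y$ be a holomorphic map of compact connected complex
manifolds. For every $\eta\in\Ktop(W)$, there exists $\xi\in\Ktop(Y)$ such that
$$\ch(\xi)\td(Y)=g_*\bigl(\ch(\eta)\td(W)\bigr).$$
\end{thm}

For a non-singular projective variety, we identify $\bigoplus_pH^{p,0}$ with
the algebra of global holomorphic forms.

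\begin{prop}\label{factorial}
Let $X$ be a non-singular projective surface, let $\alpha\in H^2(X,\Z)$, and
put
$$\sigma:=\alpha^{2,0},\qquad v:=\int_X\sigma\wedge\bar\sigma.$$
For every $n\ge1$, there exist a non-singular projective variety $Y$ birational
to $\Sym^nX$ and a class $x\in H^{2n}(Y,\Z)$ such that
$$\int_Yx^{2n,0}\cup x=\frac{v^n}{n!}.$$
\end{prop}

\begin{proof}
Let $F\subset X^n$ be the open set of $n$-tuples of distinct points. Then
$U:=F/\Sigma_n$ is a non-singular dense open subset of $\Sym^nX$, whose points
are the $n$-element subsets of $X$. The incidence variety
$$U':=\{(u,z)\in U\times X\mid z\in u\}\cong F/\Sigma_{n-1}$$
is closed in $U\times X$ and is an $n$-sheeted covering of $U$. Let $Y$ be a
non-singular projective compactification of $U$. Let $W$ be a projective
resolution of the closure of $U'$ in $Y\times X$ which is an isomorphism over
$U'$. The two projections give morphisms $g\colon W\to Y$ and $f\colon W\to X$,
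with $g^{-1}(U)=U'$.

Choose a topological line bundle on $W$ with first Chern class $f^*\alpha$.
Applying Theorem~\ref{RR} to it, we obtain $\xi\in\Ktop(Y)$ with
\begin{equation}\label{xi}
\ch(\xi)\td(Y)=g_*\bigl(f^*(e^{\alpha})\td(W)\bigr).
\end{equation}
We set $x:=c_n(\xi)\in H^{2n}(Y,\Z)$.

To compute $x^{2n,0}$, let $h$ denote, on each of $X$, $Y$ and $W$, the Hodge
projection of complex cohomology onto the subring $\bigoplus_pH^{p,0}$. Its
kernel $\bigoplus_{q>0}H^{p,q}$ is an ideal, so $h$ is a ring homomorphism. It
commutes with $f^*$ and $g_*$, since these maps preserve Hodge types; for $g_*$
this holds because $\dim W=\dim Y$ \cite[\S7.3.2]{Vo}. The degree $2i$ part of
a Todd class has type $(i,i)$, so $h(\td(Y))=1$ and $h(\td(W))=1$. As $X$ is a
surface, $\sigma^2=0$ and $h(e^\alpha)=1+\sigma$. Applying $h$ to (\ref{xi})
therefore gives
$$h(\ch(\xi))=n+\tau,\qquad\text{where }\tau:=g_*f^*\sigma\in H^{2,0}(Y).$$
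In other words, $h(\ch_1(\xi))=\tau$ and $h(\ch_i(\xi))=0$ for $i\ge2$. By
(\ref{newton}), $h$ sends the total Chern class of $\xi$ to $e^\tau$, so
$$\omega:=x^{2n,0}=\frac{\tau^n}{n!}.$$

Next we describe the form $\tau$ on $U$. The Gysin map is induced by the direct
image of currents. The direct image of $f^*\sigma$ is a closed current of type
$(2,0)$. It is thus $\bar\partial$-closed, hence a holomorphic form, and so it
equals $\tau$. Over $U$, where $g$ is a covering, the direct image is the sum
over the sheets. The pullback of $\tau$ to $F$ is therefore
$\sigma_1+\cdots+\sigma_n$, where $\sigma_i$ is the pullback of $\sigma$ from
the $i$th factor of $X^n$. The $\sigma_i$ commute and have square zero, so the
pullback of $\omega$ to $F$ is $\sigma_1\wedge\cdots\wedge\sigma_n$.

Since $\dim Y=2n$, the only Hodge component of $x$ which can pair non-trivially
with $\omega$ is $x^{0,2n}$, and this equals $\bar\omega$ because $x$ is real.
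The covering $F\to U$ has degree $n!$, and the complements of $U$ in $Y$ and of
$F$ in $X^n$ have measure zero. Hence
\[
\int_Yx^{2n,0}\cup x=\int_U\omega\wedge\bar\omega
=\frac1{n!}\int_{X^n}\bigwedge_{i=1}^n(\sigma_i\wedge\bar\sigma_i)
=\frac{v^n}{n!}.\qedhere
\]
\end{proof}

\section{The main theorem}

It remains to compare Corollary~\ref{bounded} with
Proposition~\ref{factorial}.

\begin{thm}\label{main}
Let $k$ be a subfield of $\C$, and let $X$ be a geometrically connected
non-singular projective surface over $k$ with $H^0(X,\Omega_X^2)\neq0$.
\begin{enumerate}
\item A finitely generated subring of $\cM_k=K_0(\Var_k)[1/\L]$ contains
$[\Sym^nX]$ for only finitely many $n$.
\item There is no $B(t)\in\cM_k[t]$ with $B(0)=1$ for which $B(t)\zeta_X(t)$
is a polynomial.
\end{enumerate}
\end{thm}

\begin{proof}
Extension of scalars is a ring homomorphism $\cM_k\to\cM_\C$ taking
$[\Sym^nX]$ to $[\Sym^n(X_\C)]$, so in proving (1) we may assume $k=\C$. Since
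$H^2(X,\Z)$ spans $H^2(X,\C)$ and $H^{2,0}(X)\ne0$, there is a class
$\alpha\in H^2(X,\Z)$ with $\sigma:=\alpha^{2,0}\neq0$. Then
$v:=\int_X\sigma\wedge\bar\sigma$ is positive.

Let $S\subset\cM_\C$ be a finitely generated subring, and let $R$ be as in
Corollary~\ref{bounded}. The ring $R[1/v]\subset\C$ is finitely generated, so
by the Nullstellensatz over $\Z$ \cite[Theorem~4.19]{Ei}, its quotient by a
maximal ideal is a finite field. The characteristic $l$ of this field is not
invertible in $R[1/v]$. Now suppose that $n\ge1$ and $[\Sym^nX]\in S$.
Corollary~\ref{bounded}, applied to the pair $(Y,x)$ of
Proposition~\ref{factorial}, gives $v^n/n!\in R$. Thus $n!$ is invertible in
$R[1/v]$, which forces $n<l$. This proves (1).

For (2), suppose that $B(0)=1$ and $A(t):=B(t)\zeta_X(t)$ is a polynomial. Let
$S\subset\cM_k$ be the subring generated by the finitely many coefficients of
$A(t)$ and $B(t)$. Then $B(t)$ is invertible in $S[[t]]$, so every coefficient
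of $\zeta_X(t)=B(t)^{-1}A(t)$ lies in $S$, contrary to (1).
\end{proof}

In particular, we recover the main theorem of \cite{LL3}.

\begin{cor}
For every K3 surface $X$ over $\Q$, for example the quartic
$z_0^4+z_1^4+z_2^4+z_3^4=0$ in $\bbP^3_\Q$, the series
$\zeta_X(t)\in K_0(\Var_\Q)[1/\L][[t]]$ is irrational.
\end{cor}

\begin{proof}
The canonical bundle of a K3 surface is trivial, so Theorem~\ref{main} applies.
\end{proof}

\end{document}
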